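\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ball}{Ball}
\DeclareMathOperator{\Var}{Var}

\title{Removing the Logarithmic Factors from Approximate Max Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give two randomized algorithms for $(1-\eps)$-approximate max flow on undirected graphs with polynomially bounded capacities. The first runs in $O(m+\eps^{-2}n\log^{O(1)}n)$ time. For fixed $\eps$ this is linear, and therefore optimal, as soon as the average degree exceeds a fixed power of $\log n$. The second runs in $O(\eps^{-4}m(\log\log n)^9)$ time on every graph. Both handle arbitrary demands and return a flow in the input graph.

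For fixed $\eps$, these results improve the $O(m\log^9n\log\log n)$ bound of Fleischmann, Li, and Li and the later $O(m\log^5n\log\log n)$ bound of Vaughn. The second algorithm uses a random weighted family of cuts that controls each single cut up to a constant factor in expectation. We show how to turn this guarantee into one for all cuts at once, without a union bound over cuts or edges.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be an undirected graph with $n$ vertices and $m$ capacitated edges, and let a demand $b$ prescribe the net outflow at each vertex. The approximate max flow problem asks for a flow meeting this demand whose congestion is within a factor $1+\eps$ of the least possible. Taking $b=\one_s-\one_t$ and rescaling gives a $(1-\eps)$-approximate maximum $s$--$t$ flow. Sherman~\cite{She13} and Kelner, Lee, Orecchia, and Sidford~\cite{KLOS14} solved the problem in almost-linear time. Peng~\cite{Pen16}, building on~\cite{RST14}, reached near-linear time with about $41$ logarithmic factors.

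Recent work has removed many of these factors. Starting from the bottom-up construction of Li, Rao, and Wang~\cite{LRW25}, Fleischmann, Li, and Li~\cite{FLL25} obtained running time $O(m\log^9n\log\log n+\eps^{-1}m\log^6n)$.\footnote{This is the bound in the November 2025 version. Vaughn~\cite{Vau26} quotes it with exponent $12$ in place of $9$. Our proofs do not depend on it.} Vaughn~\cite{Vau26} improved this to $O(m(\eps^{-1/2}\log^5n+\eps^{-1}\log^3n)\log\log n)$, and Wice~\cite{Wic26} has shown that even exact directed max flow takes $m\log^{O(1)}n$ time. Two obstacles separate these results from linear time.
\begin{enumerate}
\item Sherman's method~\cite{She17,JT23} makes $O(\eps^{-1}Q\log n)$ passes over the graph, where $Q$ is the quality of a congestion-approximator. A laminar approximator has $Q=\Omega(\log n)$ in the worst case~\cite{HMR25}. Thus even a free construction of an optimal one would give a bound no better than $m\log^2n$.
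\item Cut sparsifiers~\cite{BK15,FHHP19} reduce the computation of the flow \emph{value} to a graph with $n\log^{O(1)}n$ edges. They do so by raising capacities, so a flow in the sparsifier is not a feasible flow in $G$.
\end{enumerate}
We get around both obstacles.

\begin{theorem}\label{thm:main}
Let $G$ be a connected undirected graph with polynomially bounded integer capacities, let $b$ be a demand, and let $0<\eps\le1/2$. A flow that routes $b$ exactly, with congestion at most $1+\eps$ times the optimum, can be computed
\begin{enumerate}
\item[(a)] in expected time $O(m+\eps^{-2}n\log^{O(1)}n)$, with high probability; and
\item[(b)] in expected time $O\big(m(\log\log n)^9+\eps^{-4}m(\log\log n)^8\big)$, with probability at least $1-\log^{-c}n$ for any fixed $c$.
\end{enumerate}
\end{theorem}

In part (a), the coefficient of $m$ depends on neither $n$ nor $\eps$. Part (b) is a max flow analogue of the Laplacian solver of Jambulapati and Sidford~\cite{JS21}, which also has overhead $(\log\log n)^{O(1)}$.

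The natural goal is $O(m)$ time on all graphs for fixed $\eps$. We reach it when $m\ge n\log^Cn$ for a suitable constant $C$, and on sparser graphs we miss it by a factor of $(\log\log n)^9$. Our dependence on $\eps$ is worse than that of~\cite{FLL25,Vau26}, although part (b) is still faster for all $\eps\ge1/\log n$. If part (b) must succeed with high probability, keeping the best of $O(\log n)$ runs takes $m\log^{1+o(1)}n$ time for fixed $\eps$. The constants hidden in part (b) are very large.

\section{Technical Overview}

\paragraph{One pass over the edges.}
As in~\cite{She13}, we measure the unrouted demand by a soft maximum over the cuts of a congestion-approximator, and the gradient of this function gives vertex potentials. We divide the edges at random into polylogarithmically many batches and release the demand gradually. Each batch is saturated in the direction of the current potentials and is never touched again. Updating the potentials between batches costs only $O(n)$. This gives part (a). The analysis is that of online linear programming under random arrival order~\cite{AD15,GM16}, with the cuts of the approximator as constraints.

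\paragraph{Approximating one cut at a time.}
Such a sampling process needs about $\kappa^2$ samples from a cut to balance it to relative accuracy $1/\kappa$. An ordinary approximator asks for polylogarithmic $\kappa$ on all of its cuts, which is too expensive in a sparse graph. We instead construct a random family of cuts with individual accuracies $1/\kappa_C$ and $\E\sum_C\kappa_C^2=O(n)$. A demand that meets these accuracies loads any \emph{fixed} cut by at most its capacity in expectation.

The construction repeatedly shrinks the number of vertices by a large constant factor $\Omega(k)$, while each cut grows by a factor of only $O(\log^2k)$ in expectation. This follows the distributions of R\"acke~\cite{Rac08} and M\k{a}dry~\cite{Mad10}. The additional work is to make one step run in linear time and lose nothing that depends on $n$. Preconditioners that are good only in expectation were used for Laplacian systems in~\cite{CKPPR14,JS21}.

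\paragraph{From one cut to all cuts.}
A single run against this family may violate some cuts badly. The \emph{expectation} of its output, however, nearly satisfies every cut, and so it is close to a good routing of $b$. Estimating this expectation on every edge would take $\Omega(\log n)$ runs. We use only $(\log\log n)^{O(1)}$ runs. The result is close to a good routing on all but a tiny fraction of the edges, but we do not know which edges are the exceptions.

\paragraph{Tolerating an unknown sparse error.}
We make the sampling process robust to such exceptions. Whenever an edge may see a very large potential difference, it is allowed to use its whole capacity. There are few such edges, and they can be listed quickly. The remaining exceptional edges are too few to affect the potential function. We can therefore repeat the averaging step, halving the error on the ordinary edges each time while the exceptional part grows by a polylogarithmic factor. After $O(\log\log n)$ repetitions, a crude approximator is enough to finish. Edge sampling guided by a congestion-approximator also appears in~\cite{ST18,Wic26}, with polylogarithmic overhead.

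\section{Organization of the Paper}
Section~\ref{sec:dense} proves Theorem~\ref{thm:main}(a). Section~\ref{sec:family} constructs the random family of cuts, and Section~\ref{sec:solver} gives the robust sampling process. Section~\ref{sec:flow} combines them to prove Theorem~\ref{thm:main}(b). Appendix~\ref{sec:omit} proves two routine lemmas from Section~\ref{sec:prelim}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Conventions.}
Throughout, $n$ and $m$ refer to the input graph, $n$ is sufficiently large, and $\Lambda=\log\log n$. \emph{With high probability} means with probability $1-n^{-c}$ for any fixed $c$. Arithmetic, rounding, exponentials, logarithms, and drawing a random number take constant time. For a function $x$ on vertices we write $x(S)=\sum_{v\in S}x(v)$. We set $y_+=\max(y,0)$ and $\sgn0=1$.

\paragraph{Graphs.}
The input $G=(V,E,c)$ has no loops or parallel edges, since parallel edges can be merged. An edge \emph{crosses} $S\subseteq V$ if exactly one of its endpoints is in $S$. These edges form $\partial S$, and their total capacity is $\delta S$. A \emph{contraction} of $G$ identifies the vertices within each class of a partition; the classes need not be connected. We regard its vertex sets as subsets of $V$. Loops are dropped and parallel edges are merged, in linear time by radix sort.

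\paragraph{Flow.}
We orient the edges arbitrarily and measure flow as a fraction of capacity: $f\in\R^E$ sends $c_ef_e$ units along $e$. Its congestion is $\|f\|_\infty$, and $Bf\in\R^V$ is its vector of net outflows. A \emph{demand} is a vector $b\in\R^V$ with $b(V)=0$, and $f$ \emph{routes} $b$ if $Bf=b$. By the max-flow min-cut theorem,
\begin{equation}\label{eq:mfmc}
\opt(b):=\min_{Bf=b}\|f\|_\infty=\max_{\emptyset\ne S\subsetneq V}\frac{|b(S)|}{\delta S}.
\end{equation}

\paragraph{Congestion-approximators.}
All families of cuts consist of nonempty proper subsets of $V$. A family $\cC$ is a \emph{congestion-approximator of quality $Q$} if $\opt(b)\le Q\max_{C\in\cC}|b(C)|/\delta C$ for every demand $b$. The \emph{depth} of a laminar family is the largest number of its sets that contain one vertex. We use three published results.

\begin{fact}\label{fact}
In a connected graph with polynomially bounded integer capacities, each of the following can be computed with high probability.
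\begin{enumerate}
\item A laminar congestion-approximator of quality and depth $\log^{O(1)}n$, in $m\log^{O(1)}n$ time~\cite{RST14,Pen16,LRW25}.
\item A flow routing a given demand $b$ with congestion at most $(1+\eps)\opt(b)$, in $O(\eps^{-1}m\log^6n)$ time~\cite{Vau26}.
\item A reweighted subgraph with $\eps^{-2}n\log^{O(1)}n$ edges that preserves all cuts within a factor $1\pm\eps$, in $O(m+\eps^{-2}n\log^{O(1)}n)$ time~\cite{FHHP19}.
\end{enumerate}
\end{fact}

When we apply (1) or (2) to a graph smaller than the input, we temporarily attach $\lceil\sqrt n\rceil$ pendant vertices, so that the failure probability stays polynomially small in $n$.

The next lemma is a form of the ultrasparsifier reduction of~\cite{KLOS14,Pen16}. We fix its parameter $Q$ for the rest of the paper.

\begin{lemma}\label{lem:crude}
There is $Q$ with $\log n\le Q\le\log^{O(1)}n$ for which the following holds. For $G$ or any contraction of $G$, we can compute a laminar family $\cC$ of depth at most $Q$ in $O(m)$ expected time. With high probability it is a congestion-approximator of quality $Q$. Moreover, a given demand with $|b(C)|\le\delta C$ for all $C\in\cC$ can be routed with congestion at most $Q$ in $O(m)$ expected time, with high probability.
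\end{lemma}

\begin{lemma}\label{lem:laminar}
Let $\cC$ be a laminar family on a contraction of $G$ with $n'$ vertices. After $O(m)$ preprocessing we can do the following.
\begin{enumerate}
\item Given numbers on $k$ edges of $G$, sum them over $\partial C$ for every $C\in\cC$. Conversely, given numbers on the sets, sum them for each of $k$ edges over the sets it crosses. Both take $O(n'+k)$ time, with or without signs for the direction of crossing.
\item List the edges of $G$ in $\partial C$ of capacity at least $\theta$, in $O((1+\delta C/\theta)\log^2n)$ time.
\end{enumerate}
\end{lemma}

\paragraph{Guessing the optimum.}
An \emph{$\eps$-router} is an algorithm that returns a flow routing $b$, whose congestion is at most $1+\eps$ if $\opt(b)\le1$ and the run does not fail. We may assume the flow always routes $b$, since any leftover demand can be sent along a spanning tree.

Lemma~\ref{lem:crude} gives $\lambda_0$ with $\lambda_0\le\opt(b)\le Q\lambda_0$. Consider the candidates $\lambda_0(1+\eps)^i$, up to the first one that is at least $Q\lambda_0$. Accept $\lambda$ if the router achieves congestion at most $1+\eps$ on $b/\lambda$. Unless a run fails, every rejected candidate is below $\opt(b)$. Binary search finds an accepted candidate that is the first one or follows a rejected one. Hence $O(\log(\eps^{-1}\log Q))$ runs give a routing of $b$ with congestion at most $(1+\eps)^2\opt(b)$.

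\section{Linear Time on Non-Sparse Graphs}\label{sec:dense}

\begin{lemma}\label{lem:onepass}
For $\eps\ge1/n$, there is an $\eps$-router that succeeds with high probability and runs in expected time $O(m+\eps^{-2}n\log^{O(1)}n)$.
\end{lemma}

\paragraph{The algorithm.}
Take $\cC$ from Lemma~\ref{lem:crude}, so that $|\cC|\le2n$. Let $L$ be a large constant times $\ln n$, and let $T=\lceil(QL/\eps)^2\rceil$. Split each edge $e$ into
\[
1+\Big\lfloor TL\sum_{C:\,e\in\partial C}\frac{c_e}{\delta C}\Big\rfloor
\]
parallel \emph{pieces} of equal capacity. There are at most $m+2nTL$ pieces, and a piece crossing $C$ has capacity at most $\delta C/(TL)$. Assign each piece an independent uniform round in $\{1,\dots,T\}$, and let $E_t$ be the set of pieces of round $t$.

Start with $r_0=0$ and write $\rho_{t,C}=\sqrt T\,r_t(C)/\delta C$. In round $t$, compute the potentials
\[
y_t=\sum_{C\in\cC}\frac{\sinh\rho_{t-1,C}}{\delta C}\,\one_C .
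\]
Let $f_t$ saturate each piece in $E_t$ from its higher-potential endpoint to the other endpoint, and set $r_t=r_{t-1}+b/T-Bf_t$. Finally, route $r_T$ by Lemma~\ref{lem:crude} and add the result to $\sum_tf_t$.

\begin{proof}[Proof of Lemma~\ref{lem:onepass}]
By Lemma~\ref{lem:laminar}, computing the numbers of pieces takes $O(m)$ time and round $t$ takes $O(n+|E_t|)$ time. This gives the running time. The flow $\sum_tf_t$ has congestion at most $1$ and routes $b-r_T$. It therefore suffices to show that $|\rho_{T,C}|\le L$ for all $C$, since then $|r_T(C)|\le(\eps/Q)\,\delta C$.

Fix $f^*$ routing $b$ with $\|f^*\|_\infty\le1$. For a round $t$, let $s=T-t+1$ and $R_t=E_t\cup\dots\cup E_T$. Call round $t$ \emph{typical} if for all $C\in\cC$,
\[
c(R_t\cap\partial C)\le\frac{2s}T\,\delta C
\qquad\text{and}\qquad
\Big|(Bf^*|_{R_t})(C)-\frac sT\,b(C)\Big|\le\frac{\sqrt s}T\,\delta C .
\]
Both $c(R_t\cap\partial C)$ and $(Bf^*|_{R_t})(C)$ are sums of independent terms of size at most $\delta C/(TL)$, with total variance at most $s(\delta C)^2/(T^2L)$. By Bernstein's inequality, each deviates from its mean by $\sqrt s\,\delta C/T$ with probability at most $2\exp(-3L/8)$. So all rounds are typical with high probability.

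Let $\Phi_t=\sum_C\cosh\rho_{t,C}$. Condition on the first $t-1$ rounds, which determine $R_t$, and suppose that round $t$ is typical. Each piece of $R_t$ now lies in $E_t$ independently with probability $1/s$. Write $z_C=\rho_{t,C}-\rho_{t-1,C}$, and use
\[
\cosh(\rho+z)\le\cosh\rho+z\sinh\rho+z^2\exp(|z|)\cosh\rho .
\]
The flow $f_t$ maximizes $\langle y_t,Bf\rangle$ over flows $f$ on $E_t$ of congestion at most $1$. Hence the linear terms sum to
\[
\sqrt T\,\langle y_t,\,b/T-Bf_t\rangle\le\sqrt T\,\langle y_t,\,b/T-Bf^*|_{E_t}\rangle .
\]
By the second typicality condition, the right side has expectation at most $\Phi_{t-1}/\sqrt{sT}$.

For the remaining terms, $|z_C|\le(1+Y)/\sqrt T$, where $Y=T\,c(E_t\cap\partial C)/\delta C$. This $Y$ is a sum of independent variables in $[0,1]$ with $\E Y\le2$, so $\E[z_C^2\exp|z_C|]=O(1/T)$. Altogether,
\[
\E[\Phi_t\mid\text{first $t-1$ rounds}]\le\Big(1+\frac1{\sqrt{sT}}+\frac{O(1)}T\Big)\Phi_{t-1}.
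\]
The product of these factors over $s=1,\dots,T$ is $O(1)$. Thus $\E[\Phi_T\cdot\one\{\text{all rounds typical}\}]=O(n)$, and by Markov's inequality $\Phi_T\le\cosh L$ with high probability.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
It suffices to obtain congestion $(1+O(\eps))\opt(b)$. If $\eps<1/n$, then $m/\eps\le n/\eps^2$ and Fact~\ref{fact}(2) applies. Otherwise, compute the sparsifier of Fact~\ref{fact}(3), and scale and round its capacities to polynomially bounded integers. Run the binary search of Section~\ref{sec:prelim} on the sparsifier, using Lemma~\ref{lem:onepass}. The search takes $\eps^{-2}n\log^{O(1)}n$ time. By~\eqref{eq:mfmc}, it yields $\lambda$ with $\opt(b)\le\lambda\le(1+O(\eps))\opt(b)$ in $G$. Now apply Lemma~\ref{lem:onepass} once to $G$ and $b/\lambda$.
\end{proof}

\section{Congestion-Approximators of Constant Expected Quality}\label{sec:family}

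A \emph{weighted family} is a family $\cC$ of cuts, possibly with repetitions, together with weights $\kappa_C\ge1$. For a demand $r$, define
\[
\|r\|_\cC=\max_{C\in\cC}\kappa_C\frac{|r(C)|}{\delta C}.
\]

\begin{theorem}\label{thm:family}
Given $1\le R\le\log^{O(1)}n$, we can sample in $O(m\Lambda)$ expected time a weighted family $\cC=\cC^{\rm low}\cup\cC^{\rm top}$ with the following properties.
\begin{enumerate}
\item Each edge crosses $O(\Lambda)$ sets of $\cC^{\rm low}$, and these are listed explicitly. The family $\cC^{\rm top}$ is laminar, of depth at most $Q$, on a contraction of $G$ with $n'$ vertices. Given $r$, all values $r(C)$ can be computed in $O(m\Lambda)$ time.
\item All weights are at most a fixed number $\kappa_{\max}=\log^{O(1)}n$. Moreover, $\E\sum_C\kappa_C^2=O(n)$ and $\E n'=O(n/(R\kappa_{\max}^2))$.
\item For each $S\subseteq V$ there is a random variable $X_S\ge0$ with $\E X_S\le\delta S$. With high probability, $|r(S)|\le X_S\|r\|_\cC$ for all $S$ and all demands $r$.
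\end{enumerate}
\end{theorem}

\subsection{One Contraction Step}

Given a partition of the vertices, let $\out(v)$ be the capacity of the edges from $v$ to other parts.

\begin{lemma}\label{lem:step}
There are constants $W\ge2$, $K$, and $F$ for which the following holds. Let $G'$ be a connected capacitated graph without parallel edges on a set $V'$ of $\nu>K$ vertices. In time linear in the size of $G'$, we can sample a partition $\cA$ of $V'$ into parts of size at most $F$, and a map $\pi:V'\to V'$ that is constant on each part, such that
\[
\E|\pi(V')|\le\frac\nu{8W^2}
\qquad\text{and}\qquad
\E\out\big(S\,\triangle\,\pi^{-1}(S)\big)\le(W-1)\,\delta S\quad\text{for every }S\subseteq V'.
\]
\end{lemma}

Let $k$ be a large integer constant and let $K=k^4$. We will prove the two bounds with right sides $O(\nu/k)$ and $O(\log^2k)\,\delta S$, where the hidden constants are absolute. The lemma then follows by taking $k$ large enough. The running time and $F$ may depend on $k$.

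\paragraph{A sparse model.}
We first pass to a graph in which all but a few vertices have bounded degree.

\begin{claim}\label{cl:model}
In linear time we can sample a capacitated multigraph $H$ on $V'$ with at most $(K+1)\nu$ edges, and a set $Z\subseteq V'$ of \emph{terminals}, with the following properties.
\begin{enumerate}
\item $\E|Z|=O(\nu/k)$, and $\E\,\delta_HS=O(\log k)\,\delta S$ for every $S$.
\item Each nonterminal meets at most $k^5$ edges of $H$. Each component of $H$ contains a terminal or has more than $K$ vertices.
\item In any partition in which the terminals are singletons, $\out(v)\le\out_H(v)$ for every $v\notin Z$.
\end{enumerate}
\end{claim}

\begin{proof}
Each vertex puts its $K$ heaviest edges into $H$, or all of its edges if it has at most $K$. Let $Z_0$ contain each vertex independently with probability $1/k$.

Consider a vertex $v$ with more than $K$ edges. Cap the capacities at $v$ at the $K$th largest one. Call the capped values $\hat c_v(u)$ and their sum $\chi_v$. Then $\hat c_v(u)\le\chi_v/K$, and the edges that $v$ did not put into $H$ have total capacity at most $\chi_v$. Draw $s=\lceil k\ln k\rceil$ neighbors independently from the distribution $\hat c_v/\chi_v$. If some draw lies in $Z_0$, join $v$ to the first such draw by an \emph{exit edge} of capacity $\chi_v$. Otherwise $v$ \emph{fails}. The draws are distinct except with probability $s^2/K$, so $v$ fails with probability at most $s^2/K+(1-1/k)^s=O(1/k)$.

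Let $Z$ consist of $Z_0$, the failed vertices, and the at most $2(K+1)\nu/k^5$ vertices that meet more than $k^5$ edges of $H$. The exit edge of $v$ goes to $u$ with probability at most $s\,\hat c_v(u)/(k\chi_v)$. So the expected capacity between $u$ and $v$ in $H$ is at most $1+2s/k$ times their capacity in $G'$. This proves (1).

A component without terminals has no vertex with more than $K$ edges in $G'$. It therefore retains all edges at its vertices and is all of $V'$, which proves (2). For (3), the exit edge of a nonterminal ends at a terminal. It always leaves the part, and it pays for all the omitted edges.
\end{proof}

We now fix $H$ and $Z$. Until the end of this subsection, edges, capacities, and distances refer to $H$.

\paragraph{Clustering for given lengths.}
Let $w_{\max}$ be a constant chosen below. Given $w\in[1,w_{\max}]^{E(H)}$, give each edge the length $\ell_e=w_e/c_e$. Run Dijkstra's algorithm from each vertex $v$ until it has settled a terminal or $K$ vertices, counting $v$ itself. Let $\Gamma_v$ be the settled set and $\xi_v$ the distance to its last vertex. Each search takes constant time by Claim~\ref{cl:model}(2).

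The radius $\xi_v$ is the smaller of the distance to $Z$ and the distance to the $K$th closest vertex. Hence $\xi$ is $1$-Lipschitz on each component. Let $\Ball_v(\alpha)$ be the set of vertices within distance $\alpha\xi_v$ of $v$. For $\alpha<1$ it lies in $\Gamma_v$, and it contains no terminal unless $v$ is one.

We cluster in the manner of~\cite{CKR04}. Choose $\alpha$ uniformly in $[1/4,1/2]$, a uniformly random order of $V'$, and a set $Z_1$ containing each vertex independently with probability $1/k$.
\begin{itemize}
\item The \emph{center} $\gamma(v)$ is the first vertex of $\Ball_v(\alpha)$ in the order. Vertices with the same center form a part. In particular, terminals are singletons.
\item Let $\pi(v)$ be the first settled vertex of $\Gamma_{\gamma(v)}$ that lies in $Z\cup Z_1$. If there is none, let $\pi(v)=\gamma(v)$.
\item Let $P_v$ be the walk from $v$ to $\gamma(v)$ to $\pi(v)$ along the two Dijkstra trees. It is empty if $v\in Z$.
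\end{itemize}

Each $\Gamma_u$ misses $Z\cup Z_1$ with probability at most $(1-1/k)^K\le1/k$, so
\begin{equation}\label{eq:image}
\E|\pi(V')|\le|Z|+2\nu/k .
\end{equation}
The walk $P_v$ has length at most $\xi_v/2+\xi_{\gamma(v)}\le2\xi_v$. It has fewer than $2K$ edges, and every vertex on it except possibly the last is a nonterminal. By the degree bound, there is a constant $F$, depending only on $k$, such that each part has at most $F$ vertices and each edge can lie on $P_v$ for at most $F$ vertices $v$ over all outcomes.

Define the expected load of an edge by
\[
\mu^w_e=\frac1{c_e}\sum_v\E\big[\out_H(v)\cdot\one\{e\in P_v\}\big].
\]

\begin{claim}\label{cl:load}
Let $W_0=64\ln K$. Then $\sum_ew_e(\mu^w_e-W_0)\le0$. Every $\mu^w_e$ is bounded by a constant depending on $k$ and $w_{\max}$, and $\mu^w$ can be computed in linear time.
\end{claim}

\begin{proof}
We first show that every edge $e=uv$ with $v\notin Z$ satisfies
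\begin{equation}\label{eq:sep}
\Pr[\gamma(u)\ne\gamma(v)]\le16\ln K\cdot\ell_e/\xi_v .
\end{equation}
We use the logarithmic ball-growth argument found, for example, in~\cite{MN07}. Let $\Delta=2\ell_e/\xi_v$. The bound is trivial if $\Delta\ge1/4$. Otherwise, by the Lipschitz property, both $\Ball_u(\alpha)$ and $\Ball_v(\alpha)$ contain $\Ball_v(\alpha-\Delta)$ and are contained in $\Ball_v(\alpha+\Delta)$. The centers agree if the first vertex of the outer ball lies in the inner one. Given $\alpha$, they therefore differ with probability at most
\[
1-\frac{|\Ball_v(\alpha-\Delta)|}{|\Ball_v(\alpha+\Delta)|}\le\ln|\Ball_v(\alpha+\Delta)|-\ln|\Ball_v(\alpha-\Delta)| .
\]
Both logarithms lie in $[0,\ln K]$. The average over $\alpha$ telescopes to at most $4\cdot2\Delta\ln K$, proving~\eqref{eq:sep}.

It follows that $2\xi_v\,\E\out_H(v)\le32\ln K\sum_{e\ni v}w_e$ for all $v$. Since $P_v$ has length at most $2\xi_v$,
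\[
\sum_ew_e\mu^w_e\le\sum_v2\xi_v\,\E\out_H(v)\le W_0\sum_ew_e .
\]
If $e$ can lie on $P_v$, then $1/c_e\le\ell_e\le2\xi_v$. Hence $\mu^w_e\le32Fk^5w_{\max}\ln K$.

Finally, consider the event that an edge $uv$ joins different parts and $e\in P_v$. It depends only on the position of $\alpha$ among constantly many thresholds, and on the relative order and membership in $Z_1$ of constantly many vertices. Its probability can be computed exactly by enumeration, and there are only $O(\nu)$ such events to consider.
\end{proof}

\paragraph{Balancing the loads.}
As in~\cite{Rac08,Mad10}, we pass from a weighted average of the loads to individual edges by adjusting the weights. A constant number of adjustments suffices because we can afford to give up on a few edges.

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Set $w_{\max}=2F^2(K+1)k$. For each edge $e$, run online gradient ascent on the interval $[1,w_{\max}]$, with payoff $w_e\mapsto w_e(\mu^{w^t}_e-W_0)$ in step $t$. The gradients are bounded by Claim~\ref{cl:load}. So after a constant number $N$ of steps, the average regret is at most $1$ per edge~\cite{Zin03}. Let $\bar\mu$ be the average of $\mu^{w^1},\dots,\mu^{w^N}$. The total payoff in every step is nonpositive, and thus
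\[
\sum_ew_e(\bar\mu_e-W_0)\le|E(H)|\qquad\text{for all }w\in[1,w_{\max}]^{E(H)} .
\]
Call $e$ \emph{bad} if $\bar\mu_e>2W_0$. Taking $w_e=w_{\max}$ on bad edges and $w_e=1$ elsewhere shows that at most $2|E(H)|/w_{\max}\le\nu/(F^2k)$ edges are bad.

Choose $t\in\{1,\dots,N\}$ uniformly and sample the clustering for $w^t$. Whenever some $P_v$ uses a bad edge, dissolve the part of $v$ into singletons, and let $\pi$ fix each of them. At most $\nu/k$ vertices are affected, and $\out_H$ does not change at the other vertices. By~\eqref{eq:image} and Claim~\ref{cl:model}(1), $\E|\pi(V')|=O(\nu/k)$.

If $v\in S\triangle\pi^{-1}(S)$, then $v$ is an unaffected nonterminal, and $P_v$ contains an edge of $\partial_HS$ that is not bad. By Claim~\ref{cl:model}(3),
\[
\E\big[\out(S\triangle\pi^{-1}(S))\mid H,Z\big]\le\sum_{e\in\partial_HS\text{ not bad}}c_e\bar\mu_e\le2W_0\,\delta_HS .
\]
Averaging over $H$ gives $O(\log^2k)\,\delta S$, as required.
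\end{proof}

\subsection{Proof of Theorem~\ref{thm:family}}

Let $J=\lceil\log_2(RQ^2)\rceil=O(\Lambda)$ and $G_0=G$. For $j=0,\dots,J-1$, apply Lemma~\ref{lem:step} to $G_j$ to obtain $\cA_j$ and $\pi_j$. Add every nonempty subset of every part of $\cA_j$, other than $V$ itself, to $\cC^{\rm low}$ with weight $(2W)^{j+1}$. Contract the fibers of $\pi_j$ to form $G_{j+1}$. If $G_j$ has at most $K$ vertices, we instead add no sets and let $\pi_j$ be the identity. Finally, let $\cC^{\rm top}$ be the family of Lemma~\ref{lem:crude} for $G_J$, with all weights equal to $\kappa_{\max}=Q(2W)^J$.

Each level takes $O(m)$ time, and an edge crosses at most $2^{F+1}$ sets per level. The values $r(C)$ are obtained by summing $r$ through the contractions. This proves (1).

The graph $G_j$ has at most $n(8W^2)^{-j}+K$ vertices in expectation. So level $j$ contributes $O(2^{-j}n)+\log^{O(1)}n$ to $\E\sum_C\kappa_C^2$. Likewise,
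\[
\kappa_{\max}^2\,\E n'\le Q^22^{-J}n+\log^{O(1)}n=O(n/R).
\]
Since $|\cC^{\rm top}|\le2n'$, this proves (2).

For (3), let $S_0=S$, $S_{j+1}=\pi_j^{-1}(S_j)$, and $D_j=S_j\triangle S_{j+1}$. Then $S_{j+1}$ is a vertex set of $G_{j+1}$. Each part of $\cA_j$ lies inside or outside $S_{j+1}$, so
\[
r(S_j)-r(S_{j+1})=\sum_{A\in\cA_j}\pm\,r(A\cap D_j).
\]
An edge within a part $A$ crosses $A\cap D_j$ exactly when it crosses $S_j$. An edge that crosses $S_{j+1}$ but not $S_j$ joins different parts and has an endpoint in $D_j$. Therefore both $\sum_A\delta(A\cap D_j)$ and $\delta S_{j+1}$ are at most $\delta S_j+\out(D_j)$. By Lemma~\ref{lem:step} and induction, this has expectation at most $W^{j+1}\delta S$.

With high probability $\cC^{\rm top}$ has quality $Q$ in $G_J$, in which case $|r(S_J)|\le(2W)^{-J}\|r\|_\cC\,\delta S_J$. Then $|r(S)|\le X_S\|r\|_\cC$ for
\[
X_S=\sum_{j<J}(2W)^{-j-1}\sum_{A\in\cA_j}\delta(A\cap D_j)+(2W)^{-J}\delta S_J ,
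\]
and $\E X_S\le\big(\sum_{j<J}2^{-j-1}+2^{-J}\big)\delta S=\delta S$. \qed

\section{Routing Against a Weighted Family}\label{sec:solver}

Fix the demand $b$. We measure progress by the distance to a good routing of $b$, which the algorithm never sees.

\begin{definition}
A flow $f$ is \emph{$(U,\eta,\sigma)$-close} if $\|f\|_\infty\le U$ and there is a flow $f^*$ routing $b$ such that
\[
\|f^*\|_\infty\le U\qquad\text{and}\qquad\sum_e\big(|f^*_e-f_e|-\eta\big)_+\le\sigma m .
\]
\end{definition}

The procedure \textsc{Balance} takes a flow $f$ with $\|f\|_\infty\le U\le2$ and parameters $\eta,\tau,\sigma\in(0,1]$ with $1/\tau\le\log^{O(1)}n$. Let $\beta_1=4\ln n$. The procedure has two modes.
\begin{itemize}
\item In \emph{sampling mode} we require $\tau\le\eta$. We draw $\cC$ from Theorem~\ref{thm:family} with $R=Q\beta_1^2/\tau^2$.
\item In \emph{final mode} we require $\eta\le\tau/\beta_1$. We take $\cC$ from Lemma~\ref{lem:crude} applied to $G$, with all weights equal to $\kappa_{\max}=1$.
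\end{itemize}
In both modes an edge crosses at most $3Q$ sets. Put
\[
\omega=\kappa_{\max}/\tau\qquad\text{and}\qquad T=\lceil1200\,Q\beta_1^2\omega^2\rceil=\log^{O(1)}n .
\]
Note that $T$ does not depend on $\sigma$.

\begin{theorem}\label{thm:balance}
If $1/n\le\sigma\le T^{-6}$, then \textsc{Balance} returns flows $g$ and $h$ with the following properties.
\begin{enumerate}
\item $\|h\|_\infty\le4$ and $\|h\|_1\le\sigma T^4m$. For every edge, $\E\exp(|g_e|/\eta)\le6$.
\item $\|f+\E g+\E h\|_\infty\le\max(U,\|f\|_\infty+\eta)$. In final mode, $g=0$ and $\|f+h\|_\infty\le U$.
\item If $f$ is $(U,\eta,\sigma)$-close, then $\|b-B(f+g+h)\|_\cC\le4\tau$ with probability at least $1-1/T$.
\item The expected running time is $O(m\Lambda(\eta/\tau)^2\log^2(1/\sigma))$ in sampling mode and $O(m)$ in final mode.
\end{enumerate}
\end{theorem}

\subsection{The Procedure}

Let $\omega_C=\kappa_C/\tau$. Define $A\in\R^{\cC\times E}$ and $a\in\R^\cC$ by
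\[
(Az)_C=\omega_C\frac{(Bz)(C)}{\delta C},\qquad a_C=\omega_C\frac{(b-Bf)(C)}{\delta C}.
\]
Thus $\sum_e|A_{Ce}|=\omega_C\le\omega$. We start with $g=h=0$. After $t$ rounds, the \emph{imbalance} is $\rho=(t/T)\,a-A(g+h)$. Let $\beta_0=\ln(2/\sigma)\le\beta_1$, and define
\[
\psi(\rho)=\cosh(\beta_0\rho)+\exp(-3\beta_1)\cosh(\beta_1\rho),\qquad\Phi=\sum_{C\in\cC}\psi(\rho_C).
\]
The first term of $\psi$ determines the sampling rates. The second is negligible for $|\rho|\le2$, and it is what keeps every imbalance below $4$. Finally, give each edge the rate
\[
N_e=1+4\beta_0^2\eta^2\sum_C\omega_C|A_{Ce}|\le T .
\]

Each of the $T$ rounds proceeds as follows, with $x=A^\top\psi'(\rho)$ evaluated at the start of the round.
\begin{enumerate}
\item Call $C$ \emph{hot} if $\cosh(\beta_0\rho_C)\ge1/(\sigma T^2)$. If the hot sets contribute more than $T^2m$ to $\Phi$, stop and return the current $g$ and $h$.
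\item Call $e$ \emph{heavy} if $|A_{Ce}|\psi(\rho_C)\ge1/(\sigma T)$ for some $C$, and \emph{light} otherwise. For each heavy edge, add $(U\sgn x_e-f_e)/T$ to $h_e$. In final mode the round ends here.
\item Sample each light edge independently with probability $N_e/T$. For each set $C$, let
\[
Y_C=\sum_{e\text{ sampled}}\frac{\eta|A_{Ce}|}{N_e},\qquad
\beta_C=\begin{cases}\beta_0&\text{if }|\rho_C|\le1,\\ \beta_1&\text{otherwise.}\end{cases}
\]
Here $\rho$ is again the imbalance at the start of the round. Cancel every sampled edge that crosses a set with $Y_C>1/(2\beta_C)$.
\item For each sampled edge that was not cancelled, add $(\eta/N_e)\sgn x_e$ to $g_e$.
\end{enumerate}

\begin{claim}\label{cl:heavy}
Only hot sets make edges heavy. In a round that passes Step 1, there are at most $\sigma T^4m$ hot sets and at most $\sigma T^4m/4$ heavy edges.
\end{claim}

\begin{proof}
A set that is not hot has $|\rho_C|<1$ and hence $\psi(\rho_C)<2/(\sigma T^2)$. Since $|A_{Ce}|\le\omega\le T/4$, it makes no edge heavy. A hot set contributes at least $1/(\sigma T^2)$ to $\Phi$, and it makes at most $\omega\sigma T\psi(\rho_C)$ edges heavy. Both bounds now follow from the test in Step 1.
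\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:balance}(1) and (2)]
A heavy step has size at most $4/T$, so the bounds on $h$ follow from Claim~\ref{cl:heavy}. Given $\cC$, the number of times $e$ is sampled is dominated by a binomial variable with mean $N_e\ge1$. Hence $\E\exp(|g_e|/\eta)\le\exp(N_e(\exp(1/N_e)-1))\le6$.

Consider $f_e$ plus $T$ times the conditional expectation of the step on $e$ in one round. This equals $\pm U$ if $e$ is heavy. It is within $\eta$ of $f_e$ if $e$ is light or the procedure has stopped. Averaging over the rounds and the history gives the first claim of (2). In final mode, $f_e+h_e$ is a convex combination of $f_e$, $U$, and $-U$.
\end{proof}

\subsection{Convergence Analysis}

We have $|\psi'|\le\beta_1\psi$. We also have
\begin{equation}\label{eq:taylor}
\psi(\rho_C+z)\le\psi(\rho_C)+\psi'(\rho_C)z+2\beta_C^2\psi(\rho_C)z^2\qquad\text{for }|z|\le1/\beta_C .
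\end{equation}
Indeed, if $|\rho_C|\le1$, then on this range $\psi''(\rho_C+z)\le3\beta_0^2\psi(\rho_C)+\beta_1^2\exp(-\beta_1)\le4\beta_0^2\psi(\rho_C)$. If $|\rho_C|>1$, then $\psi''(\rho_C+z)\le3\beta_1^2\psi(\rho_C)$.

\begin{lemma}\label{lem:drift}
Suppose that $f$ is $(U,\eta,\sigma)$-close. Conditioned on $\cC$ and on the history, one round increases $\Phi$ by at most $(m+2\Phi)/T$ in expectation.
\end{lemma}

\begin{proof}
Let $f^*$ witness closeness and let $d=f^*-f$. Then $a=Ad$ and $\|d\|_\infty\le4$. If the round adds $p$ to $g+h$, then $\rho$ changes by $z=A(d/T-p)$.

\emph{Step sizes.} In sampling mode, every light edge satisfies
\begin{equation}\label{eq:step}
\frac{\eta|A_{Ce}|}{N_e}\le\frac1{4\beta_C^2\,\eta\omega_C}\le\frac1{4\beta_C}\qquad\text{for all }C .
\end{equation}
If $|\rho_C|\le1$, the first inequality follows from the definition of $N_e$. If $|\rho_C|>1$, then $\psi(\rho_C)\ge1/\sigma$, so lightness gives $|A_{Ce}|\le1/T$, which suffices. The second inequality holds because $\eta\omega_C\ge\eta/\tau\ge1$. Consequently,
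\[
\E Y_C\le\frac{\eta\omega_C}T\qquad\text{and}\qquad\Var Y_C\le\frac1{4\beta_C^2T}.
\]
In final mode these bounds hold with $Y_C=0$.

\emph{Quadratic terms.} The term $d/T$ and the heavy steps together contribute at most $8\omega/T\le1/(2\beta_1)$ to $|z_C|$. By the cancellation rule, the light steps contribute at most $\min(Y_C,1/(2\beta_C))$. So~\eqref{eq:taylor} applies, and
\[
\E z_C^2\le\Var Y_C+(9\omega/T)^2\le\frac1{2\beta_C^2T}.
\]
The quadratic terms of~\eqref{eq:taylor} therefore sum to at most $\Phi/T$ in expectation.

\emph{Linear terms.} These sum to $\langle x,d-Tp\rangle/T$. A heavy edge contributes $x_ef^*_e-U|x_e|\le0$ to this inner product. For a light edge, we claim that
\begin{equation}\label{eq:gain}
\E[Tx_ep_e]\ge\Big(\eta-\frac1{\beta_1\omega}\Big)|x_e| .
\end{equation}
In final mode the left side is zero and the right side is nonpositive. In sampling mode, condition on $e$ being sampled. By~\eqref{eq:step}, a set $C$ cancels $e$ only if the other edges contribute more than $1/(4\beta_C)$ to $Y_C$. By Markov's inequality and a union bound over the sets that $e$ crosses, $e$ is cancelled with probability at most $3Q\cdot4\beta_1\omega/T\le1/(\beta_1\omega)$. This proves~\eqref{eq:gain}.

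A light edge has $|x_e|\le3Q\beta_1/(\sigma T)\le1/\sigma$. Also, $\|x\|_1\le\beta_1\omega\Phi$. Hence
\[
\E\langle x,d-Tp\rangle\le\sum_{e\text{ light}}(|d_e|-\eta)_+|x_e|+\frac{\|x\|_1}{\beta_1\omega}\le m+\Phi .
\]
Adding the linear and quadratic terms completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:balance}(3)]
Let $\Phi_t$ be the potential after $t$ rounds, frozen if the procedure stops. By Lemma~\ref{lem:drift}, $(1+2/T)^{-t}(\Phi_t+m)$ is a nonnegative supermartingale. Every set is crossed by some edge, so $|\cC|\le3Qm$ and $\Phi_0+m\le7Qm$. By the maximal inequality, $\Phi_t$ ever exceeds $T^2m$ with probability at most $7\exp(2)\,Q/T^2\le1/T$. Otherwise all $T$ rounds are completed, and at the end
\[
\psi(\rho_C)\le T^2m<n^4/2\le\psi(4)\qquad\text{for all }C .
\]
So $|\rho_C|\le4$ for all $C$, which is the claimed bound.
\end{proof}

\subsection{Running Time}

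\begin{proof}[Proof of Theorem~\ref{thm:balance}(4)]
Consider sampling mode first. Computing $\cC$, all $\delta C$, all $a_C$, and all $N_e$ takes $O(m\Lambda)$ expected time. Within the same bound we list each $\partial C$, for $C\in\cC^{\rm low}$, in order of capacity; one radix sort of the edges suffices. We generate the rounds in which each edge is sampled in advance, using geometric random variables, and ignore a sample if its edge turns out to be heavy. By Theorem~\ref{thm:family}(2), the expected number of samples is
\[
\E\sum_eN_e=m+4\beta_0^2(\eta/\tau)^2\,\E\sum_C\kappa_C^2=O\big(m(\eta/\tau)^2\log^2(1/\sigma)\big).
\]

For $C\in\cC^{\rm low}$ we store $(A(g+h))_C$ and evaluate $\rho_C$ on demand. A sampled edge therefore spends $O(\Lambda)$ time on these sets. Between updates, $\rho_C$ is an affine function of $t$, so the rounds in which $C$ is not hot form an interval. At each update we compute the ends of this interval and file $C$ under those rounds. This maintains the list of hot sets in constant time per update.

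The sets of $\cC^{\rm top}$ are all reevaluated in every round. By Lemma~\ref{lem:laminar}(1), their contributions to $x_e$, the values $Y_C$, the cancellations, and the new imbalances take $O(n')$ time per round, plus constant time per sampled or heavy edge. Since $T=O(R\kappa_{\max}^2)$, we have $\E[Tn']=O(n)$.

It remains to find and process the heavy edges. Those caused by a hot set $C$ are the edges of $\partial C$ of capacity at least $\theta$, where $\delta C/\theta=\omega_C\sigma T\psi(\rho_C)$. We list them from the sorted list or by Lemma~\ref{lem:laminar}(2). By the count in Claim~\ref{cl:heavy}, Steps 1 and 2 take $O(\sigma T^4m(Q+\log^2n))=O(\sigma T^5m)$ time per round. The total is $O(m)$ because $\sigma\le T^{-6}$.

In final mode nothing is sampled. We maintain all sets on demand, as we did for $\cC^{\rm low}$, and list the heavy edges by Lemma~\ref{lem:laminar}(2). A heavy edge finds the sets it crosses by walking through the laminar family in $O(Q)$ time. The total is again $O(m)$.
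\end{proof}

The running time does not depend on $f$ being close. This lets us call \textsc{Balance} with a wrong guess of the optimum.

\section{Building the Flow}\label{sec:flow}

\subsection{Averaging Independent Runs}

\begin{lemma}\label{lem:refine}
Let $f$ be $(U,\eta,\sigma)$-close with $U\le2$, and let $\log^{-O(1)}n\le\eta'\le\eta\le1$. Let $T$ be the number of rounds of \textsc{Balance} in sampling mode with $\tau=\eta'/10$, and suppose that $1/n\le\sigma\le T^{-6}$. In expected time $O(m\Lambda(\eta/\eta')^4\log^3(1/\sigma))$ we can compute a flow $f'$ that, with probability at least $1-\sigma$, is $(U',\eta',T^5\sigma)$-close, where
\[
U'=\max(U,\|f\|_\infty+\eta)+\eta' .
\]
\end{lemma}

\begin{proof}
Run \textsc{Balance} independently $M=\Theta((\eta/\eta')^2\log(1/\sigma))$ times, each time with a fresh family. Let $\hat g$ be the average of the outputs $g$; the outputs $h$ are discarded. Let $f'$ be $f+\hat g$ with each coordinate clipped to $[-U',U']$. The running time follows from Theorem~\ref{thm:balance}(4).

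We construct the new witness from the exact mean $\bar f=f+\E g+\E h$. Let $r=b-B(f+g+h)$ be the residual demand of one run. Call the run \emph{good} if the events of Theorem~\ref{thm:family}(3) and Theorem~\ref{thm:balance}(3) both hold. This has probability at least $1-2/T$.

Fix a cut $S$. In a good run, $|r(S)|\le4\tau X_S$. In every run, $r=B(f^*-f-g-h)$, so $|r(S)|\le\sum_{e\in\partial S}c_e(8+|g_e|)$. Theorem~\ref{thm:balance}(1) gives $\E g_e^2=O(1)$. By Cauchy--Schwarz and $T\ge\beta_1^2/\tau^2$,
\[
|(b-B\bar f)(S)|=|\E\,r(S)|\le4\tau\,\E X_S+O(T^{-1/2})\,\delta S\le5\tau\,\delta S .
\]
The flow $\bar f$ is not random, so this holds for all cuts simultaneously. By~\eqref{eq:mfmc}, there is a flow $f^{**}$ routing $b$ with $\|f^{**}-\bar f\|_\infty\le5\tau=\eta'/2$. By Theorem~\ref{thm:balance}(2), $\|f^{**}\|_\infty\le U'$.

Clipping does not increase the distance to $f^{**}$ in any coordinate. Thus
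\[
\sum_e\big(|f^{**}_e-f'_e|-\eta'\big)_+\le\|\E h\|_1+\sum_e\big(|\hat g_e-\E g_e|-\eta'/2\big)_+ .
\]
The first term is at most $\sigma T^4m$. For the second, Theorem~\ref{thm:balance}(1) and Bernstein's inequality for subexponential variables give
\[
\Pr\big[|\hat g_e-\E g_e|>y\eta\big]\le2\exp\big(-\Omega(M\min(y,y^2))\big).
\]
Integrating over $y\ge\eta'/(2\eta)$ shows that each summand has expectation at most $\sigma^2$, if the constant in $M$ is large enough. By Markov's inequality, the sum is at most $\sigma m$ with probability at least $1-\sigma$. Finally, $T^4+1\le T^5$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(b)}

It suffices to obtain congestion $(1+O(\eps))\opt(b)$ for $\eps\le1/4$. If $\eps\le\log^{-2}n$, then Fact~\ref{fact}(2) already runs in $O(\eps^{-4}m)$ time. So assume that $\eps>\log^{-2}n$. We construct an $8\eps$-router.

\paragraph{Parameters.}
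Let $\eta_0=1$ and $\eta_i=2^{1-i}\eps$ for $i\ge1$. Let $I=O(\Lambda)$ be the first index with $\eta_I\le\eps/(Q\beta_1)$. We will call \textsc{Balance} in sampling mode with $\tau=\eta_i/10$ for $1\le i\le I$, and in final mode with $\tau=\eps/Q$. Let $P=\log^{O(1)}n$ be an upper bound on $T$ in all of these calls, and set
\[
\sigma_i=P^{-5(I-i)-6}\qquad(0\le i\le I).
\]
Then $\log(1/\sigma_i)=O(\Lambda^2)$ and $1/n\le\sigma_i\le P^{-6}$.

\paragraph{Correctness.}
If $\opt(b)\le1$, then $f_0=0$ is $(U_0,\eta_0,\sigma_0)$-close with $U_0=1$. Apply Lemma~\ref{lem:refine} $I$ times. Except with probability $\sum_{i<I}\sigma_i\le P^{-6}$, we obtain flows $f_i$ that are $(U_i,\eta_i,\sigma_i)$-close. Since $f_0=0$, we have $U_1=1+\eps$. After that, $U_{i+1}\le U_i+\eta_i+\eta_{i+1}$. Hence $U_i\le1+4\eps\le2$ throughout.

Now run \textsc{Balance} on $f_I$ in final mode with $\tau=\eps/Q$. The choice of $I$ makes this legal. By Theorem~\ref{thm:balance}, $\|f_I+h\|_\infty\le1+4\eps$, and
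\[
|(b-B(f_I+h))(C)|\le\frac{4\eps}Q\,\delta C\qquad\text{for all }C\in\cC .
\]
The last bound holds surely, because final mode makes no random choices once $\cC$ is fixed. With high probability, Lemma~\ref{lem:crude} routes the remaining demand with congestion at most $4\eps$. The sum of the two flows routes $b$ with congestion at most $1+8\eps$.

\paragraph{Total time.}
The first application of Lemma~\ref{lem:refine} takes $O(\eps^{-4}m\Lambda^7)$ expected time. Each of the other $O(\Lambda)$ applications has $\eta/\eta'=2$ and takes $O(m\Lambda^7)$. The last two steps take $O(m)$. The binary search of Section~\ref{sec:prelim} calls the router $O(\log(\eps^{-1}\log Q))=O(\Lambda)$ times, for a total of $O(m\Lambda^9+\eps^{-4}m\Lambda^8)$. The failure probability is $O(\Lambda P^{-6})$, which is below $\log^{-c}n$ if $P$ is a large enough power of $\log n$. \qed

\appendix

\section{Omitted Proofs}\label{sec:omit}

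\subsection{Proof of Lemma~\ref{lem:crude}}

We give the proof for $G$; the proof for a contraction is the same. Let $D=\lceil\log^an\rceil$, where $a$ exceeds the exponents in the running times of Fact~\ref{fact}(1) and (2). Compute a maximum spanning tree $\mathcal T$ in $O(m)$ expected time~\cite{KKT95}. Let $H$ consist of $\mathcal T$ and each other edge independently with probability $1/D$, with unchanged capacities.

\paragraph{The subgraph preserves cuts.}
We claim that with high probability $\delta S\le\zeta\,\delta_HS$ for all $S$, where $\zeta=O(D\log n)$. Fix a threshold $\theta$ and let $G_\theta$ consist of the edges of capacity at least $\theta$. The edges of $\mathcal T$ in $G_\theta$ form a spanning forest of $G_\theta$. So the edge set of a cut of $G_\theta$ is determined by its tree edges, and at most $n^j$ such edge sets have $j$ tree edges.

Let $C_0$ be a large constant. If such a cut has at most $C_0jD\ln n$ non-tree edges, its tree edges are already an $\Omega(1/(D\log n))$ fraction of it. Otherwise, by a Chernoff bound, at least a $1/(2D)$ fraction of its non-tree edges are sampled, except with probability $n^{-C_0j/8}$. Take a union bound over the cuts and the at most $m$ distinct graphs $G_\theta$. Summing over $\theta=1,2,\dots$ proves the claim.

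\paragraph{Shrinking the subgraph.}
Root $\mathcal T$. Mark the root, the endpoints of sampled edges, and the vertices whose depth lies in the least common residue class modulo $D$. Close the marked set under lowest common ancestors. It has $O(m/D)$ vertices in expectation.

The paths from the marked vertices to their nearest marked proper ancestors are edge-disjoint. Delete an edge of least capacity from each of them. This turns $\mathcal T$ into a forest $\mathcal F$ with one marked vertex per component, and we root each component at that vertex. Any path of $2D$ vertices in $\mathcal T$ contains a marked vertex, so $\mathcal F$ has height at most $2D$.

For $e\in\mathcal F$, let $C_e$ be the set of vertices below $e$ in $\mathcal F$. It has no marked vertex. Its boundary in $H$ consists of $e$ and at most one deleted edge, which lies on the same path as $e$. Hence $\delta_HC_e\le2c_e$.

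The contraction $H/\mathcal F$ has $O(m/D)$ edges in expectation. So Fact~\ref{fact}(1) gives a laminar approximator for it, of quality $Q_0=\log^{O(1)}n$, in $O(m)$ expected time. Let $\cC$ consist of its sets and the sets $C_e$. This family is laminar and has polylogarithmic depth.

\paragraph{Routing.}
Suppose that $|b(C)|\le\delta C\le\zeta\,\delta_HC$ for all $C\in\cC$. Send all demand to the roots along $\mathcal F$, with congestion at most $2\zeta$. Route the resulting demand in $H/\mathcal F$ with congestion at most $2\zeta Q_0$, using Fact~\ref{fact}(2). A sampled edge joins two roots directly. The flow on a deleted edge is extended along its whole path, which does not increase the congestion. The total congestion is at most $2\zeta(1+Q_0)$ and the expected time is $O(m)$. Take $Q$ to be at least this congestion, the depth of $\cC$, and $\log n$. \qed

\subsection{Proof of Lemma~\ref{lem:laminar}}

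Represent $\cC$ by a tree whose leaves are the $n'$ vertices. The sets crossed by an edge are those on the tree path between its endpoints, excluding their lowest common ancestor. That ancestor can be found in constant time~\cite{HT84}. Part (1) now follows by taking subtree sums or root-to-node prefix sums.

For part (2), number the vertices of $G$ so that each set of $\cC$ is an interval. Group the edges by $\lfloor\log_2c_e\rfloor$, giving $O(\log n)$ groups. In each group, list both orientations $(u,v)$ of every edge in order of $u$; one radix sort does this for all groups. Build a balanced binary tree on each list, storing at each node the least and greatest $v$ below it. This takes $O(m)$ time.

In one group, the pairs with $u\in C$ and $v\notin C$ can then be reported in $O(\log n)$ time, plus $O(\log n)$ per pair. We do so in every group that can contain a capacity of at least $\theta$. Each reported edge has capacity at least $\theta/2$, so at most $2\,\delta C/\theta$ edges are reported. We discard those of capacity below $\theta$. \qed

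\end{document}
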